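\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bsP}{\boldsymbol P}
\newcommand{\bsE}{\boldsymbol E}
\newcommand{\eE}{\mathcal E}
\newcommand{\eH}{\mathcal H}
\newcommand{\eJ}{\mathcal J}
\newcommand{\eX}{\mathcal X}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[An exact large deviation principle]{Exact large deviations for the Betti numbers and the stable critical points of random polynomials}
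\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60F10, 60D05, 60G15, 14P25, 32U15}
\keywords{Gaussian random functions, critical points, Kostlan polynomials, Betti numbers, large deviations, Monge--Amp\`ere energy}

\begin{abstract}
We prove that, for $0<a<1$, a Kostlan random hypersurface of degree $d$ in $\RP^m$ has total Betti number at least $ad^m$ with probability $\exp\bigl(-(I_m(a)+o(1))d^{m+1}\bigr)$, where
$I_m(a)=\frac1{2\cdot m!}\int_0^{a^{1/m}}x^m\artanh x\,dx$.
The same law governs the number of stable critical points. We also find the limit shape of the hypersurface conditioned on this event.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an integer $m\geq2$. The Kostlan polynomial of degree $d$ is
\[
P(x)=\sum_{|\alpha|=d}\xi_\alpha v_\alpha(x),\qquad v_\alpha(x):=\sqrt{\frac{d!}{\alpha!}}\;x^\alpha,\qquad x\in\bR^{m+1},
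\]
where the $\xi_\alpha$ are independent standard normal variables. It restricts to an isotropic Gaussian random function on the sphere $S^m$. At the scale $d^{-1/2}$ this function converges to one of the Euclidean random functions for whose critical points Nicolaescu \cite{Ni} proved a central limit theorem.

The number of critical points of $P$ and the total Betti number of
\[
V:=\{P=0\}\subset\RP^m
\]
are typically of order $d^{m/2}$, but both can be as large as $d^m$. Hypersurfaces near this upper end are the classical objects of Hilbert's sixteenth problem, and Gayet and Welschinger \cite{GW1} raised the question of how rare they are. The best published bounds for their probability have the form $e^{-cd}$.

We answer this question by proving a large deviation principle with speed $d^{m+1}$ and an explicit rate function, in every dimension. The proof converts critical points into Monge--Amp\`ere mass, and the probability of producing them into Monge--Amp\`ere energy.

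\subsection*{Notations}
\begin{itemize}
\item $b_*(X)$ is the sum of the Betti numbers of $X$ with coefficients in $\bZ/2$.
\item For $z,w\in\bC^{m+1}$ we set $z\cdot w:=\sum_j z_jw_j$ and $|z|^2:=z\cdot\bar z$.
\item $\eH$ is the space of complex homogeneous polynomials of degree $d$ on $\bC^{m+1}$, with the norm $\|\cdot\|$ for which $(v_\alpha)$ is orthonormal. Its dimension is $N:=\binom{d+m}m\geq d^m/m!$. The vector $v(z):=(v_\alpha(z))_\alpha$ has length $|z|^d$.
\item $dd^c:=\frac i{2\pi}\partial\bar\partial$, and $\omega:=dd^c\log|z|^2$ is the Fubini--Study form, so that $\omega^m$ is a probability measure on $\CP^m$. We abbreviate ``plurisubharmonic'' to ``psh''.
\item $c,C,C_0,\dotsc$ are positive constants that do not depend on $d$. The degree $d$ is always assumed to be large.
\end{itemize}

\section{Statement of the main results}

\subsection{The setup}
Almost surely the complex hypersurface $V_\bC:=\{P=0\}\subset\CP^m$ is nonsingular, and we consider only such $P$. Our first random variable is
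\[
B_d:=b_*(V).
\]
The second one counts critical points. For a symmetric matrix $A$ of size $m+1$ put $q_A(z):=z\cdot Az$. Let $\bA$ be the Hilbert--Schmidt ball of radius $1/d$ about the identity in the space of real symmetric matrices. For $A\in\bA$ define
\[
f_A:\RP^m\setminus V\to\bR,\qquad f_A:=\log\frac{q_A^d}{P^2}.
\]
The critical points of $f_A$ are the antipodal pairs of critical points of $P$ on the nearly round ellipsoid $\Sigma_A:=\{q_A=1\}$. The number of \emph{stable critical points} of $P$ is
\[
Z_d:=\operatorname*{ess\,inf}_{A\in\bA}\;\#\{\text{critical points of }f_A\}.
\]
We will see in Subsection \ref{ss: generic} that
\begin{equation}\label{morse}
B_d-(m+1)\leq Z_d\leq d^m .
\end{equation}

For $\lambda,a\in[0,1]$ we set
\[
T(\lambda):=\int_0^\lambda\artanh x\,dx,\qquad W(\lambda):=\int_0^\lambda x^m\artanh x\,dx,\qquad I_m(a):=\frac{W(a^{1/m})}{2\cdot m!}.
\]
The function $I_m$ is continuous and strictly increasing on $[0,1]$. We extend it by $+\infty$ outside this interval.

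Finally, we measure the distance to the real locus by the function $r:\CP^m\to[0,\infty]$ given by
\[
\cosh r(z)=\frac{|z|^2}{|z\cdot z|}.
\]
It vanishes exactly on $\RP^m$. For $\lambda\in[0,1)$ we put $r_\lambda:=\artanh\lambda$ and
\begin{equation}\label{ulam}
u_\lambda:=\begin{cases}\lambda r-T(\lambda)-\log\cosh r,& r\leq r_\lambda,\\ 0,& r\geq r_\lambda.\end{cases}
\end{equation}

\subsection{The main results}
In the next two statements $X_d$ stands for either $B_d$ or $Z_d$.

\begin{theorem}\label{th: main}
The following hold.
\begin{enumerate}
\item If the integers $k=k(d)$ satisfy $k/(d\log d)^{m/2}\to\infty$ and $\limsup k/d^m<1$, then
\begin{equation}\label{main}
\log\bsP\bigl[\,X_d\geq k\,\bigr]\sim-d^{m+1}I_m\bigl(k/d^m\bigr)\quad\text{as }d\to\infty.
\end{equation}
\item The random variables $X_d/d^m$ satisfy the large deviation principle with speed $d^{m+1}$ and rate function $I_m$.
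\end{enumerate}
\end{theorem}

\begin{theorem}\label{th: shape}
Let $a\in(0,1)$ and $\lambda=a^{1/m}$. Conditionally on the event $\{X_d\geq ad^m\}$, the functions
\[
\varphi_d:=\frac1d\log\frac{|P(z)|^2}{|z|^{2d}}
\]
converge in probability to $u_\lambda$ in $L^1(\CP^m)$. In particular, the currents $\frac1d[V_\bC]$ converge weakly, in conditional probability, to $\omega+dd^cu_\lambda$.
\end{theorem}

\begin{remark}
(a) Expanding $\artanh$ in a power series gives
\[
I_2(1)=\frac{1+2\log2}{24},\qquad I_3(1)=\frac1{36}.
\]
For a plane curve, $B_d$ is twice the number of components. So the probability that a random plane curve attains the fraction $1-\ve$ of Harnack's bound is $\exp\bigl(-\bigl(\frac{1+2\log 2}{24}+o(1)\bigr)d^3\bigr)$, where $d\to\infty$ and then $\ve\to0$.

(b) When $(d\log d)^{m/2}\ll k\ll d^m$, formula \eqref{main} reads
\[
\log\bsP\bigl[\,X_d\geq k\,\bigr]\sim-\frac1{2(m+2)\,m!}\cdot\frac{k^{1+2/m}}d .
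\]

(c) Outside the tube $\{r\leq r_\lambda\}$ the limit current is $\omega$, as it is without conditioning. Inside the tube it is $\lambda\,dd^cr$, which is $\lambda$ times the average of the complexified real hyperplanes. Thus, near the real locus, $V_\bC$ is distributed like a union of $\lambda d$ equidistributed real hyperplanes.

(d) Three things are not proved here. For hypersurfaces that are exactly maximal we obtain only the upper bound $\exp(-(I_m(1)+o(1))d^{m+1})$. For the number of all critical points on the round sphere we obtain only the lower bound in \eqref{main}. The range $d^{m/2}\ll k\leq C(d\log d)^{m/2}$ is not covered.
\end{remark}

\subsection{Outline of the proof}
Suppose that $Y$ is a set of $k$ critical points of $f_A$. We attach to it the Hermitian form
\begin{equation}\label{hY}
\fh_Y(h):=\|h\|^2+d^{2C_0}\sum_{y\in Y}\Bigl|\frac{h(y)}{P(y)}\Bigr|^2,\qquad h\in\eH,
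\end{equation}
where $C_0$ is a large constant. Its unit ball consists of perturbations of $P$ which, to first order, change each critical value by a small fraction of itself. The upper bound in \eqref{main} follows from four facts.
\begin{enumerate}
\item $\log\det\fh_Y$ is bounded below in terms of the Monge--Amp\`ere energy of the potential of $\fh_Y$ (Subsection \ref{ss: energy}).
\item The cheapest potential that places the mass $\lambda^m$ on $\RP^m$ is $u_\lambda$ (Subsection \ref{ss: extremal}).
\item For a generic $A$, each point of $Y$ forces the potential of $\fh_Y$ to place almost $d^{-m}$ of its mass next to $\RP^m$ (Subsections \ref{ss: generic} and \ref{ss: mass}).
\item The probability that $\det\fh_Y\geq e^{2t}$ is essentially at most $e^{-t}$ (Subsection \ref{ss: upper}).
\end{enumerate}
None of these steps loses a constant factor in the exponent. For the lower bound we construct, in Subsection \ref{ss: robust}, nearly maximal hypersurfaces that survive perturbations of a size independent of the degree. In Subsection \ref{ss: lower} we compute the cost of making $P$ resemble one of them.

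\subsection{Related work}
The typical behavior is well understood. The expected Betti numbers of $V$ have order $d^{m/2}$ by the work of Gayet and Welschinger \cite{GW2,GW3}, and Nazarov and Sodin \cite{NS} proved a law of large numbers for the number of components. The central limit theorem of \cite{Ni} was extended by Ancona, Gass, Letendre and Stecconi \cite{AGLS} to a setting that includes Kostlan polynomials. For concentration at volume speed see \cite{BDFZ,RV}.

On the far tail, Gayet and Welschinger \cite{GW1} proved that curves within $O(d)$ components of maximality are exponentially rare in $d$. Diatta and Lerario \cite{DL} obtained $\bsP[B_d\geq ad^m]\leq Ce^{-cd}$ for all $a>0$ and all $m$. Ancona \cite{An} proved rarefaction on arbitrary real projective manifolds, a generality that we do not attempt. The speed $d^{m+1}$ is known for hole and overcrowding events of complex zeros \cite{SZZ}. In one variable there is a large deviation principle for the empirical measure of the zeros \cite{ZZ,Bu}; it rests on their explicit joint density.

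Several ingredients are borrowed. Lemma \ref{lemma: chow} is the analytic form, due to Zhang \cite{Zh} and Donaldson \cite{Do}, of the Chow stability of the Veronese embedding. The link between stability and multiplicities goes back to Mumford \cite{Mu}, and the link between energy and volumes of balls of sections to Berman and Boucksom \cite{BB}. The proof of Proposition \ref{prop: iso} combines the variational principle of \cite{BBGZ} with an integration by parts in the spirit of Rumely's formula \cite{Ru}. Using critical values as coordinates is the idea of the Lyashko--Looijenga map \cite{Lo}. The lower bound is a version of the barrier method of \cite{NS,GW2}, and it starts from the asymptotically maximal hypersurfaces of Itenberg--Viro \cite{IV} and Bertrand \cite{Be}.

\section{Proof of the main results}

\subsection{Hermitian forms and their energy}\label{ss: energy}
For a bounded $\omega$-psh function $u$ on $\CP^m$ we set
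\[
\omega_u:=\omega+dd^cu,\qquad\mu_u:=\omega_u^m,\qquad\eE(u):=\frac1{m+1}\sum_{j=0}^m\int u\;\omega_u^j\wedge\omega^{m-j}.
\]
Then $\mu_u$ is a probability measure. We use the following standard facts; see \cite{BBGZ,GZ} and, for {\bf E3}, \cite[\S2]{BBEGZ}.

\smallskip\noindent{\bf E1.} $\eE$ is increasing, $\eE(u+c)=\eE(u)+c$, and
\[
\eJ(u,w):=\eE(u)-\eE(w)+\int(w-u)\,d\mu_u\geq0 .
\]

\noindent{\bf E2.} If $u_t$ is a smooth family such that $(z,\tau)\mapsto u_{\operatorname{Re}\tau}(z)$ is $\omega$-psh on $\CP^m\times\bC$, then $t\mapsto\eE(u_t)$ is convex, with derivative $\int\dot u_t\,d\mu_{u_t}$.

\smallskip\noindent{\bf E3.} If $\sup u_j=\sup w=0$ and $\eJ(u_j,w)\to0$, then $u_j\to w$ in $L^1$.

\smallskip\noindent{\bf E4.} Every $\omega$-psh function is a decreasing limit of smooth ones, and $\eE$ extends to all $\omega$-psh functions by continuity along decreasing sequences. If $u\leq w$, $u\neq w$ and $w$ is bounded, then $\eE(u)<\eE(w)$.

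\smallskip
Let $\fh$ be a positive definite Hermitian form on $\eH$, and let $\det\fh$ be its determinant in the basis $(v_\alpha)$. Its \emph{potential} is the smooth $\omega$-psh function
\[
u_\fh(z):=\frac1d\log\frac{|H(z)|^2}{|z|^{2d}},\qquad|H(z)|=\sup_{\fh(h)\leq1}|h(z)|,
\]
where $H=(h_1,\dotsc,h_N)$ is any $\fh$-orthonormal basis.

\begin{lemma}[Zhang, Donaldson]\label{lemma: chow}
$\log\det\fh\geq-dN\,\eE(u_\fh)$.
\end{lemma}

\begin{proof}
Choose a $\|\cdot\|$-orthonormal basis $(g_j)$ that diagonalizes $\fh$, with eigenvalues $e^{\theta_j}$. The family
\[
u_t:=\frac1d\log\sum_je^{-t\theta_j}\frac{|g_j(z)|^2}{|z|^{2d}}
\]
satisfies the hypothesis of {\bf E2}, with $u_0=0$ and $u_1=u_\fh$. Unitary invariance gives $\int|g_j|^2|z|^{-2d}\omega^m=1/N$. By convexity,
\[
\eE(u_\fh)\geq\int\dot u_0\,\omega^m=-\frac1{dN}\sum_j\theta_j.\qedhere
\]
\end{proof}

\subsection{The cost of charging the real locus}\label{ss: extremal}
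We will use twice the following consequence of Stokes' formula. Suppose that $\{s\leq t\}$ is compact, that $s$ is smooth without critical points near $\{s=t\}$, and that $F(s)$ is bounded and psh, with $F$ smooth near $t$. Then
\begin{equation}\label{stokes}
\int_{\{s\leq t\}}\bigl(dd^cF(s)\bigr)^m=F'(t)^m\int_{\{s=t\}}d^cs\wedge(dd^cs)^{m-1}.
\end{equation}

\begin{lemma}\label{lemma: ulam}
The function $u_\lambda$ is continuous and $\omega$-psh, $\sup u_\lambda=0$, and $\eE(u_\lambda)=-W(\lambda)$.
\end{lemma}

\begin{proof}
Up to a scalar and a real rotation, a point with $z\cdot z\neq0$ is $\cosh(r/2)e_0+i\sinh(r/2)e_1$. Hence $e^{r(z)}$ is the maximum of $|(x+ix')\cdot z|^2/|z\cdot z|$ over the real orthonormal pairs $(x,x')$. So $r$ is psh off the quadric $\{z\cdot z=0\}$, and there $\omega=dd^c\log\cosh r$.

Since $T(\lambda)=\lambda r_\lambda-\log\cosh r_\lambda$, the line $\lambda r-T(\lambda)$ is tangent to $\log\cosh r$ at $r_\lambda$. Thus $u_\lambda\leq0$, and off the quadric $\omega_{u_\lambda}=dd^cF(r)$ with $F$ convex and increasing. Near the quadric $u_\lambda=0$. So $u_\lambda$ is $\omega$-psh.

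By Lemma \ref{lemma: r}, $\omega^m(\{r\leq t\})=\tanh^mt$. Taking $s=r$ and $F=\log\cosh$ in \eqref{stokes}, we see that the boundary integral equals $1$. Hence $\mu_{u_\lambda}(\{r\leq t\})=\lambda^m$ for $0<t<r_\lambda$. This means that $\mu_{u_\lambda}$ has mass $\lambda^m$ on $\RP^m$ and no mass on $\{0<r<r_\lambda\}$.

For $x<x'$, by {\bf E1} the difference $\eE(u_{x'})-\eE(u_x)$ lies between the integrals of $u_{x'}-u_x$ against $\mu_{u_x}$ and against $\mu_{u_{x'}}$. The function $u_{x'}-u_x$ equals $T(x)-T(x')$ on $\RP^m$, and it is $O((x'-x)^2)$ on $\{r\geq r_x\}$. Therefore $\frac d{dx}\eE(u_x)=-x^m\artanh x$.
\end{proof}

\begin{proposition}\label{prop: iso}
For every $\lambda\in(0,1)$ and every bounded $\omega$-psh function $u\leq0$,
\[
-\eE(u)\geq W(\lambda)+\frac\lambda m\Bigl(\int(r_\lambda-r)_+\,d\mu_u-\lambda^mr_\lambda\Bigr)+\frac1m\eJ(u,u_\lambda).
\]
\end{proposition}

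\begin{proof}
The function $g:=(\log\cosh r_\lambda-\log\cosh r)_+$ is continuous. It is $\omega$-psh because $-\log\cosh r=\log(|z\cdot z|/|z|^2)$ is. Let $\Theta:=\sum_{j=0}^{m-1}\omega_u^j\wedge\omega^{m-1-j}$, so that $dd^cu\wedge\Theta=\mu_u-\omega^m$. Writing $\omega=\omega_g-dd^cg$ and integrating by parts, we get
\begin{align*}
(m+1)\eE(u)&=\int u\,d\mu_u+\int u\,\omega_g\wedge\Theta-\int g\,(\mu_u-\omega^m)\\
&\leq\int u\,d\mu_u-\int g\,d\mu_u+\int g\,\omega^m .
\end{align*}
By the definition of $\eJ$ and Lemma \ref{lemma: ulam},
\[
\int u\,d\mu_u=\eE(u)+W(\lambda)+\int u_\lambda\,d\mu_u-\eJ(u,u_\lambda).
\]
Moreover $g-u_\lambda=\lambda(r_\lambda-r)_+$, and Lemma \ref{lemma: r} gives
\[
\int g\,\omega^m=\int_0^{r_\lambda}\tanh^{m+1}t\,dt=\lambda^{m+1}r_\lambda-(m+1)W(\lambda).
\]
Substituting these three identities we obtain
\[
m\,\eE(u)\leq-mW(\lambda)-\lambda\int(r_\lambda-r)_+\,d\mu_u+\lambda^{m+1}r_\lambda-\eJ(u,u_\lambda).\qedhere
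\]
\end{proof}

\subsection{Generic ellipsoids}\label{ss: generic}
In this subsection and the next, $P$ is a fixed real polynomial with $V_\bC$ nonsingular. The constants do not depend on $P$.

Let $\Sym$ be the space of complex symmetric matrices of size $m+1$. Consider the polynomials of degree $d$
\[
G^A_{ij}(z):=(Az)_i\,\partial_jP(z)-(Az)_j\,\partial_iP(z)
\]
and the incidence variety
\[
\eX:=\bigl\{\,([z],A)\in\CP^m\times\Sym\;:\;G^A_{ij}(z)=0\ \ \forall i,j\,\bigr\}.
\]
For $z\neq0$ we have $\nabla P(z)\neq0$, and the map $A\mapsto Az$ is onto. So these equations are linear in $A$ of constant rank $m$. Hence $\eX$ is a vector bundle over $\CP^m$ whose total dimension is $\dim\Sym$. The projection $\pi:\eX\to\Sym$ is proper.

For $A\in\bA$, the critical points of $f_A$ are the real points of $\pi^{-1}(A)$ at which $P\neq0$. Such a point is nondegenerate if it is a regular point of $\pi$.

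\begin{lemma}\label{lemma: generic}
There are a constant $C_1$ and a hypersurface $\Delta\subset\Sym$, depending on $P$, with the following properties, where $\delta:=d^{-C_1}$.
\begin{enumerate}
\item If $A\in\bA\setminus\Delta$, then $f_A$ is a Morse function.
\item Call $A\in\bA$ \emph{regular} if its distance to $\Delta$ exceeds $\delta$. The regular matrices fill at least half of the volume of $\bA$.
\item If $A$ is regular, then the preimage under $\pi$ of the complex ball $B(A,\delta)$ is a disjoint union of graphs of holomorphic maps $\sigma:B(A,\delta)\to\CP^m$. Each of them satisfies $|d\sigma|\leq C/\delta$ on $B(A,\delta/4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eX'\subset\eX$ consist of the critical points of $\pi$ and of the points lying over the hyperplanes $z_j=0$ and $z_i=\pm2z_j$, $i\neq j$. In each affine chart, $\eX'$ is cut out by equations of degree $O(d)$ in a fixed number of variables. By B\'ezout's inequality \cite{He}, the degrees of its components add up to at most $d^C$.

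The image $\pi(\eX')$ is a proper algebraic subset of $\Sym$, by Sard's theorem and a count of dimensions. A linear projection does not increase the degree. Hence $\pi(\eX')$ lies in a hypersurface $\Delta$ of degree at most $d^C$. This gives (i), and Lemma \ref{lemma: tube} gives (ii).

If $A$ is regular, then over $B(A,\delta)$ the map $\pi$ is a proper local biholomorphism, hence a trivial covering. Let $\sigma$ be one of its sheets, and let $z_j$ be the largest coordinate of $\sigma(A)$. The functions $(z_i/z_j)\circ\sigma$ are holomorphic, omit the values $\pm2$, and have modulus at most $1$ at $A$. Schottky's theorem, applied on the complex lines through $A$, bounds them by an absolute constant on $B(A,\delta/2)$. Cauchy's estimates now give (iii).
\end{proof}

We can now justify \eqref{morse}. Let $A\in\bA\setminus\Delta$. The Morse function $f_A$ is proper and bounded below, so it has at least $b_*(\RP^m\setminus V)$ critical points. By duality this number equals $b_*(\RP^m,V)$, which is at least $b_*(V)-(m+1)$. On the other hand, the critical points are isolated common zeros of polynomials of degree $d$ on $\CP^m$, so there are at most $d^m$ of them.

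\subsection{Critical points carry Monge--Amp\`ere mass}\label{ss: mass}

\begin{lemma}\label{lemma: well}
Let $\Omega\subset\bC^m$ be a bounded open set, and let $H$ be a holomorphic map from a neighborhood of $\overline\Omega$ to $\bC^N\setminus\{0\}$. Suppose that $|H|\geq\rho$ on $\partial\Omega$, and that $|H(y)|\leq\theta\rho$ for some $y\in\Omega$ and some $\theta<1$. Then
\[
\int_\Omega\bigl(dd^c\log|H|^2\bigr)^m\geq(1-\theta)^{2m}.
\]
\end{lemma}

\begin{proof}
Let $\rho'\in(\theta\rho,\rho)$ be a regular value of $|H|$, and put $\Omega':=\Omega\cap\{|H|<\rho'\}$. By \eqref{stokes},
\[
\int_{\Omega'}\bigl(dd^c\log|H|^2\bigr)^m=\rho'^{\,-2m}\int_{\Omega'}\bigl(dd^c|H|^2\bigr)^m .
\]
The map $H$ sends $\Omega'$ properly into the ball of radius $\rho'$. Its image is therefore an $m$-dimensional analytic set through $H(y)$. By Lelong's inequality \cite[\S15]{Ch}, the volume of this set in $B(H(y),\rho'-\theta\rho)$ is at least that of a flat ball of the same radius. So the last integral is at least $(\rho'-\theta\rho)^{2m}$. Now let $\rho'\to\rho$.
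\end{proof}

\begin{proposition}\label{prop: mass}
The constant $C_0$ in \eqref{hY} can be chosen so that the following holds. Suppose that $\|P\|\leq d^{m+2}$, that $A$ is regular, and that $Y$ is a set of $k$ critical points of $f_A$. Then the potential $u$ of $\fh_Y$ satisfies $u\leq0$ and
\[
\mu_u\bigl(\{r\leq d^{-m-2}\}\bigr)\geq\frac{k-\frac12}{d^m}.
\]
\end{proposition}

\begin{proof}
We have $u\leq0$ because $\fh_Y\geq\|\cdot\|^2$. Let $H$ be an $\fh_Y$-orthonormal basis. The polynomials $G_{ij}^A$ vanish on $Y$, and the operators $z_l\partial_j$ have norm at most $d$ on $\eH$. Hence $\fh_Y(G^A_{ij})^{1/2}\leq Cd^{m+3}$. Together with the definition of $\fh_Y$ this yields
\begin{equation}\label{Hbounds}
|H(z)|\geq cd^{-m-3}\max_{i,j}|G^A_{ij}(z)|,\qquad|H(y)|\leq d^{-C_0}|P(y)|\quad(y\in Y).
\end{equation}

At the points where $P(z)\neq0$ and $z\cdot z\neq0$ we define
\[
\Gamma(z):=\frac{q_A(z)}{d\cdot P(z)}\nabla P(z)-Az,\qquad A(z):=A+\frac{\Gamma(z)z^\top+z\Gamma(z)^\top}{z\cdot z}.
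\]
The matrix $A(z)$ depends only on $[z]$. Euler's identity gives $z\cdot\Gamma(z)=0$. Therefore $A(z)z=Az+\Gamma(z)$ is parallel to $\nabla P(z)$, that is, $([z],A(z))\in\eX$. Euler's identity also gives
\begin{equation}\label{GGamma}
\sum_iz_iG^A_{ij}(z)=d\cdot P(z)\,\Gamma_j(z).
\end{equation}

Fix $y\in Y$, represented by a real unit vector, and use the affine chart $z=y+w$, $w\cdot y=0$. Put $\eta:=\delta d^{-m-4}$. Let $\Omega_y$ be the connected component containing $y$ of the set defined by
\begin{equation}\label{three}
|w|<d^{-m-3},\qquad|P(z)-P(y)|<\tfrac12|P(y)|,\qquad|\Gamma(z)|<\eta .
\end{equation}
On $\Omega_y$ we have $|A(z)-A|\leq C\eta<\delta/4$. By connectedness, the continuous map $z\mapsto([z],A(z))$ sends $\Omega_y$ into the sheet $\sigma_y$ through $(y,A)$. In other words,
\[
[z]=\sigma_y\bigl(A(z)\bigr),\qquad z\in\Omega_y .
\]
Distinct sheets are disjoint, so the sets $\Omega_y\subset\CP^m$, $y\in Y$, are pairwise disjoint.

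We claim that $|\Gamma|=\eta$ on $\partial\Omega_y$. Given $z\in\Omega_y$, set $A_t:=A+t(A(z)-A)$ and $z_t:=\sigma_y(A_t)$ for $t\in[0,1]$. By Lemma \ref{lemma: generic}, this path from $y$ to $z$ has speed at most $Cd^{-m-4}$ in our chart. Along it,
\[
\nabla P(z_t)=\frac{d\cdot P(z_t)}{q_{A_t}(z_t)}A_tz_t,\qquad\text{so that}\qquad\Bigl|\frac{\partial}{\partial t}P(z_t)\Bigr|\leq Cd^{-m-3}|P(z_t)| .
\]
Hence $|w|\leq Cd^{-m-4}$ and $|P(z)-P(y)|\leq\frac14|P(y)|$ on $\Omega_y$. The first two inequalities in \eqref{three} thus remain strict on $\partial\Omega_y$, which proves the claim.

By \eqref{Hbounds} and \eqref{GGamma}, we have $|H|\geq cd^{-m-2}\eta|P(y)|$ on $\partial\Omega_y$. If $C_0$ is large enough, Lemma \ref{lemma: well} applies with $\theta=1/(4md^m)$. It shows that $d^m\mu_u(\Omega_y)\geq1-\frac12d^{-m}$. Finally, $r\leq C|w|\leq d^{-m-2}$ on $\Omega_y$. We conclude by summing over the $k\leq d^m$ points of $Y$.
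\end{proof}

\subsection{Critical values and the upper bound}\label{ss: upper}
From now on $P$ is random again.

\begin{lemma}\label{lemma: values}
Fix $A\in\bA$, $n\geq1$ and a Borel function $\phi:\bR^n\to[0,\infty)$. Then
\[
\bsE\Bigl[\,\sum_{x_1,\dotsc,x_n}|v(x_1)\wedge\dotsb\wedge v(x_n)|\;\phi\bigl(P(x_1),\dotsc,P(x_n)\bigr)\Bigr]\leq d^{Cn}\int_{\bR^n}\phi ,
\]
where each $x_i$ runs over the nondegenerate critical points of $P|_{\Sigma_A}$.
\end{lemma}

\begin{proof}
The norm of the wedge product is at most $\sum_S|D_S|$. Here $S$ runs over the at most $N^n$ sets of $n$ multi-indices, and $D_S:=\det(v_\alpha(x_i))_{\alpha\in S,\,i\leq n}$. Fix $S$ and condition on the coefficients $\xi_\alpha$, $\alpha\notin S$. The remaining vector $\xi_S\in\bR^n$ has density at most $1$. Consider the equations
\begin{equation}\label{system}
\nabla P(x_i)=d\cdot t_iAx_i,\qquad q_A(x_i)=1,\qquad i=1,\dotsc,n .
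\end{equation}
They say that $x_i$ is a critical point of $P|_{\Sigma_A}$ with critical value $t_i$.

The solutions $(\xi_S,x,t)$ at which all the $x_i$ are nondegenerate form a transversally cut out $n$-manifold, with $\xi_S$ as local coordinates. On this manifold $\partial t_i/\partial\xi_\alpha=v_\alpha(x_i)$, because $x_i$ is critical. So the map $t$ has Jacobian $D_S$.

For a fixed value of $t$, the preimages with $D_S\neq0$ are nondegenerate solutions of \eqref{system}, viewed as $(m+2)n$ equations of degree at most $d$ in the $(m+2)n$ unknowns $(\xi_S,x)$. By B\'ezout's theorem there are at most $d^{(m+2)n}$ of them. The area formula gives
\[
\int_{\bR^n}\sum_x|D_S|\,\phi(t)\,d\xi_S\leq d^{(m+2)n}\int_{\bR^n}\phi .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop: det}
Let $1\leq k\leq d^m$ and $t>0$. Outside an event of probability at most
\[
d^{Ck}e^{-t}+d^Ce^{-d^{m+2}},
\]
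the inequality $Z_d\geq k$ implies the following: $\|P\|\leq d^{m+2}$, and there are a regular $A$ and a set $Y$ of $k$ critical points of $f_A$ with $\det\fh_Y<e^{2t}$.
\end{proposition}

\begin{proof}
Put $\Lambda:=d^{m+2}$ and fix $A\in\bA$. On $\Sigma_A$ we have $c\leq|v(x)|\leq C$. We discard three events.

The first is $\{\|P\|>\Lambda\}$, which has probability at most $e^{-\Lambda}$. The second is the event that some nondegenerate critical point has $|P(x)|<e^{-\Lambda}$. By Lemma \ref{lemma: values} with $n=1$, it has probability at most $d^Ce^{-\Lambda}$.

To define the third, let $\psi(s):=1/|s|$ if $e^{-\Lambda}\leq|s|\leq e^\Lambda$, and $\psi(s):=0$ otherwise. Set
\[
\Xi:=1+\sum_{n=1}^k\;\sum_{x_1,\dotsc,x_n}|v(x_1)\wedge\dotsb\wedge v(x_n)|\prod_{i=1}^n\psi\bigl(P(x_i)\bigr).
\]
Since $\int\psi=4\Lambda$, Lemma \ref{lemma: values} gives $\bsE[\Xi]\leq d^{Ck}$. The third event is $\{d^{C_0k}\,\Xi\geq e^t\}$. Its probability is at most $d^{Ck}e^{-t}$.

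Outside these three events, every set $Y$ of $k$ nondegenerate critical points of $f_A$, represented on $\Sigma_A$, satisfies
\[
\det\fh_Y=\sum_{Y'\subset Y}\Bigl|\bigwedge_{y\in Y'}\frac{d^{C_0}v(y)}{P(y)}\Bigr|^2\leq\bigl(d^{C_0k}\,\Xi\bigr)^2<e^{2t}.
\]
So if $Z_d\geq k$ and the conclusion fails for $P$, then $P$ lies in one of the three events for almost every regular $A$. The regular matrices fill half of $\bA$, and the proposition follows from Fubini's theorem.
\end{proof}

Now let $2\leq k\leq d^m$, and define $\lambda$ by $\lambda^m=(k-1)/d^m$. Let $u$ be as in Proposition \ref{prop: mass}. Since $r_\lambda\geq\lambda\geq1/d$, we have
\[
\int(r_\lambda-r)_+\,d\mu_u\geq r_\lambda\bigl(1-d^{-m-1}\bigr)\frac{k-\frac12}{d^m}\geq\lambda^mr_\lambda .
\]
Proposition \ref{prop: iso} gives $-\eE(u)\geq W(\lambda)$. By Lemma \ref{lemma: chow},
\[
\tfrac12\log\det\fh_Y\geq\tfrac12\,dN\,W(\lambda)\geq d^{m+1}I_m(\lambda^m).
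\]
Taking $t=d^{m+1}I_m(\lambda^m)$ in Proposition \ref{prop: det}, we arrive at the upper bound
\begin{equation}\label{upper}
\bsP\bigl[\,Z_d\geq k\,\bigr]\leq\exp\Bigl(-d^{m+1}I_m\Bigl(\frac{k-1}{d^m}\Bigr)+Ck\log d\Bigr),\qquad2\leq k\leq d^m .
\end{equation}

\subsection{Robust nearly maximal hypersurfaces}\label{ss: robust}
Hypersurfaces obtained by patchworking are too ill conditioned to be used directly. We use one of them, of fixed degree, as a local model and repeat it.

\begin{proposition}\label{prop: robust}
For every $\ve>0$ there are $\kappa,C>0$ with the following property. For every large $L$ and either parity, there is a sum $Q$ of spherical harmonics on $S^m$, of that parity and of degree at most $L$, such that $\|Q\|_{L^2}\leq C$ and
\[
b_*\bigl(\{F=0\}/\pm\bigr)\geq(1-\ve)L^m
\]
whenever $F$ is a smooth function of the same parity, $0$ is a regular value of $F$, and $\|F-Q\|_{C^1}\leq\kappa$.
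\end{proposition}

\begin{proof}
Put $\ve':=\ve/4$.

\smallskip\noindent{\bf Step 1: the local model.}
By Bertrand's theorem \cite[Thm.~1.3]{Be}, applied to the unit cube, there are nonsingular real hypersurfaces of multidegree $(D-1,\dotsc,D-1)$ in $(\mathbb P^1)^m$ whose real parts have total Betti number $(1+o(1))\,m!\,D^m$ as $D\to\infty$. In generic affine coordinates such a hypersurface is given by a real polynomial $R$ of degree less than $D$ in each variable.

Let $\bB\subset\bR^m$ be a large closed ball. Then $M:=\{R=0\}\cap\bB$ is transversal to $\partial\bB$, and it is a deformation retract of $\{R=0\}$. Both $\partial M$ and the part of the hypersurface at infinity have total Betti number $O(D^{m-1})$, by the Smith--Thom inequality. Hence we can fix $D$ so large that
\[
\beta:=b_*(M)-b_*(\partial M)\geq(1-\ve')\,m!\,D^m .
\]
Every function that is $C^1$-close to $R$ on $\bB$ has a zero set in $\bB$ diffeomorphic to $M$.

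\smallskip\noindent{\bf Step 2: a trigonometric polynomial.}
Let $\nu_m$ be the volume of the unit ball of $\bR^m$. The ball is a limit of sums of segments. So there are vectors $a_1,\dotsc,a_p\in\mathbb Q^m$, any $m$ of them independent, such that
\[
K:=D\sum_{i=1}^p[-a_i,a_i]
\]
lies in the open unit ball and has volume at least $(1-\ve')\nu_m$. Put $s_i(x):=\sin(a_i\cdot x+\gamma_i)$. For generic phases $\gamma_i$, no $m+1$ of these functions have a common zero.

For a set $J$ of $m$ indices, write $s_J:=(s_i)_{i\in J}$, and call the zeros of $s_J$ the \emph{$J$-vertices}. The vertices form a periodic set of density
\[
\sum_J\frac{|\det(a_i)_{i\in J}|}{\pi^m}=\frac{\vol K}{(2\pi D)^m}.
\]
For $\tau>0$ define the periodic function
\[
f:=\sum_{|J|=m}R(s_J/\tau)\prod_{i\notin J}s_i^D .
\]
It has degree at most $D$ in each $s_i$, so all its frequencies lie in $K$.

Near a $J$-vertex we use the coordinates $s_J/\tau$, and we call the region $\{s_J/\tau\in\bB\}$ a \emph{patch}. As $\tau\to0$, the term of $f$ indexed by $J$ converges in $C^1(\bB)$ to a nonzero multiple of $R$. Consider a term indexed by $J'\neq J$, and let $l:=|J'\setminus J|=|J\setminus J'|\geq1$. Its first factor is $O(\tau^{-(D-1)l})$ in $C^1(\bB)$, and its second factor is $O(\tau^{Dl})$. So this term tends to $0$.

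There are finitely many vertices modulo the periods. We can therefore fix $\tau$ so small that the patches are disjoint, and that every function $C^1$-close to $f$ has, in each patch, a zero set diffeomorphic to $M$.

\smallskip\noindent{\bf Step 3: passage to the sphere.}
Choose finitely many disjoint small balls in $\RP^m$, with normal coordinates $\psi_j$, such that $|\nabla(\zeta\cdot\psi_j)|\leq\theta<1$ for all $\zeta\in K$. Choose smooth cutoffs $\chi_j$ supported in these balls and equal to $1$ on slightly smaller balls. We can arrange that the smaller balls have total coordinate volume at least $(1-\ve')\vol\RP^m$.

Lift each ball to $S^m$. Let $F_L$ be equal to $\chi_j\,f(L\psi_j)$ on the lifts, and extend it to $S^m$ with the prescribed parity. Since $\nu_m\vol\RP^m=(2\pi)^m/m!$, for large $L$ the smaller balls contain at least
\[
\frac{(1-\ve')^3L^m}{m!\,D^m}
\]
rescaled patches.

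Suppose that $\|F-F_L\|_{C^1}\leq2\kappa$, with $\kappa$ small and independent of $L$. Then the hypersurface $\{F=0\}/\pm$ meets each of these patches in a copy of $M$. Let $M'$ be the union of these copies. The Mayer--Vietoris sequence for $M'$ and the closure of its complement gives
\[
b_*\bigl(\{F=0\}/\pm\bigr)\geq b_*(M')-b_*(\partial M')\geq(1-\ve')^4L^m\geq(1-\ve)L^m .
\]

Let $Q$ be the orthogonal projection of $F_L$ on the harmonics of degree at most $L$. It remains to show that $\|F_L-Q\|_{C^1}\to0$. The function $F_L$ is a finite sum of terms $be^{iLS}$, where $b$ and $S$ are smooth, do not depend on $L$, and $|\nabla S|\leq\theta$ on the support of $b$. For $\ell>L$ put
\[
E_\ell:=\ell(\ell+m-1),\qquad b_1:=\frac b{E_\ell-L^2|\nabla S|^2}.
\]
The denominator is at least $(1-\theta^2)\ell^2$. Therefore
\[
be^{iLS}=(\Delta_{S^m}+E_\ell)\bigl(b_1e^{iLS}\bigr)+b'e^{iLS},\qquad\|b'\|_{C^n}\leq C_n\ell^{-1}\|b\|_{C^{n+2}} .
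\]
The first term on the right is orthogonal to the harmonics of degree $\ell$. Iterating, we find that the component of $F_L$ of degree $\ell$ has $L^2$-norm $O(\ell^{-n})$ for every $n$, uniformly in $L<\ell$. Its $C^1$-norm is at most $\ell^C$ times larger. Summing over $\ell>L$ completes the proof.
\end{proof}

\subsection{The lower bound}\label{ss: lower}
Let $(Y_{\ell j})$ be an $L^2$-orthonormal basis of spherical harmonics, where $\ell$ denotes the degree. On $S^m$ we can write
\[
P=\sum_{\ell\leq d,\;\ell\equiv d\bmod2}w_\ell\sum_j\xi_{\ell j}Y_{\ell j},\qquad w_\ell^2=2\pi^{\frac{m+1}2}\frac{\Gamma(\frac{d+\ell}2+1)}{\Gamma(\frac{d+\ell+m+1}2)}\;2^{-d}\binom d{\frac{d-\ell}2},
\]
with independent standard normal $\xi_{\ell j}$; see \cite[Example 1]{FLL} and \cite[\S2]{DL}. Since $2T(x)=(1+x)\log(1+x)+(1-x)\log(1-x)$, Stirling's formula gives
\[
d^{-C_2}e^{-\frac d2T(\ell/d)}\leq w_\ell\leq d^{C_2}e^{-\frac d2T(\ell/d)} .
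\]

Let $k$ be as in Theorem \ref{th: main}(i), and fix a small $\ve>0$. Set
\[
L:=\Bigl\lceil\Bigl(\frac k{1-\ve}\Bigr)^{1/m}\Bigr\rceil,\qquad\lambda:=\frac{(1+\ve)L}d,\qquad\varsigma:=e^{-\frac d2T(\lambda)} .
\]
Then $\lambda$ stays bounded away from $1$, and $L^2/(d\log d)\to\infty$. Let $Q=\sum Q_{\ell j}Y_{\ell j}$ be given by Proposition \ref{prop: robust}, with the parity of $d$. Consider the event
\begin{equation}\label{barrier}
\bigl|\,w_\ell\xi_{\ell j}-\varsigma d^{C_3}Q_{\ell j}\,\bigr|\leq\varsigma d^{C_2+1}\quad\text{for all }\ell,j .
\end{equation}
If the constant $C_3$ is large enough, then on this event $\|\varsigma^{-1}d^{-C_3}P-Q\|_{C^1}\leq\kappa$, and hence $B_d\geq k$.

For $\ell>\lambda d$, condition \eqref{barrier} follows from $|\xi_{\ell j}|\leq d$. With probability at least $1/2$, this holds for all such $\ell$ and $j$.

For $\ell\leq\lambda d$, condition \eqref{barrier} confines $\xi_{\ell j}$ to an interval of half-length at least
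\[
\exp\Bigl(-\frac d2\bigl(T(\lambda)-T(\ell/d)\bigr)\Bigr).
\]
The center of this interval is $0$ if $\ell>L$. It lies in $[-1,1]$ if $\ell\leq L$, because then $d(T(\lambda)-T(\ell/d))\geq\ve L^2/d\gg\log d$.

The number $n(s)$ of pairs $(\ell,j)$ with $\ell\leq s$ and $\ell\equiv d\bmod 2$ is at most $(s+m)^m/m!$. By independence,
\begin{align*}
-\log\bsP\bigl[\,B_d\geq k\,\bigr]&\leq CL^m+\frac d2\int_0^\lambda n(xd)\artanh x\,dx\\
&\leq(1+o(1))\,d^{m+1}I_m(\lambda^m).
\end{align*}
Here $\lambda^m\leq(1+C\ve)k/d^m$. We also have
\begin{equation}\label{regvar}
\frac{I_m((1+\ve)a)}{I_m(a)}\to1\quad\text{as }\ve\to0,\ \text{uniformly for }0<a\leq a_0<1 .
\end{equation}
Letting $\ve\to0$, we obtain
\begin{equation}\label{lower}
\log\bsP\bigl[\,B_d\geq k\,\bigr]\geq-(1+o(1))\,d^{m+1}I_m(k/d^m).
\end{equation}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th: main}]
Since $I_m(a)\geq ca^{1+2/m}$, the hypothesis on $k$ makes the term $Ck\log d$ in \eqref{upper} negligible. By \eqref{regvar}, changing $k$ by a bounded amount does not affect the right-hand side of \eqref{main}. So (i) follows from \eqref{morse}, \eqref{upper} and \eqref{lower}.

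For (ii), recall that $0\leq X_d/d^m\leq1+o(1)$, and that $I_m$ is continuous and strictly increasing on $[0,1]$. The upper bound for closed sets then follows from (i). Part (i) also shows that $X_d/d^m\to0$ in probability, and that
\[
\log\bsP\bigl[\,a\leq X_d/d^m<a'\,\bigr]\sim-d^{m+1}I_m(a),\qquad0<a<a'<1 .
\]
This gives the lower bound for open sets.
\end{proof}

For the limit shape we need one more estimate.

\begin{lemma}\label{lemma: small}
If $w$ is a continuous $\omega$-psh function, then
\[
\bsP\bigl[\,\varphi_d\leq w\,\bigr]\leq\exp\Bigl(\frac{d^{m+1}}{2\cdot m!}\bigl(\eE(w)+o(1)\bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\fh(h):=\int|h|^2|z|^{-2d}e^{-dw}\omega^m$. The mean value inequality on balls of radius $1/d$ gives $u_\fh\leq w+o(1)$ uniformly. By Lemma \ref{lemma: chow}, $\log\det\fh\geq-dN(\eE(w)+o(1))$.

If $\varphi_d\leq w$, then $\fh(P)\leq1$. This real ellipsoid has Gaussian measure at most $(\det\operatorname{Re}\fh)^{-1/2}$. Finally, $\det\operatorname{Re}\fh\geq\det\fh$, because $\log\det$ is concave and $\operatorname{Re}\fh=\frac12(\fh+\bar\fh)$.
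\end{proof}

\begin{proof}[Proof of Theorem \ref{th: shape}]
Let $p_d:=\bsP[X_d\geq ad^m]$. By Theorem \ref{th: main} there are numbers $\ve_d\to0$, with $\ve_d\geq d^{-1/2}$, such that $\log p_d\geq-d^{m+1}(I_m(a)+\ve_d)$. We apply Proposition \ref{prop: det} with
\[
k=\lceil ad^m\rceil-m-1,\qquad t=d^{m+1}\bigl(I_m(a)+2\ve_d\bigr).
\]
The exceptional event has probability $o(p_d)$. Let $\mathcal G_d$ be the part of $\{X_d\geq ad^m\}$ that lies outside it.

Take any polynomials $P\in\mathcal G_d$ along a sequence of degrees, and let $u^d$ be the potentials of the corresponding forms $\fh_Y$. Lemma \ref{lemma: chow} and Proposition \ref{prop: mass} give
\[
-\eE(u^d)\leq W(\lambda)+o(1),\qquad\int(r_\lambda-r)_+\,d\mu_{u^d}\geq\lambda^mr_\lambda-o(1).
\]
Proposition \ref{prop: iso}, applied to $u^d-\sup u^d$, then shows that $\sup u^d\to0$ and $\eJ(u^d,u_\lambda)\to0$. By {\bf E3}, $u^d\to u_\lambda$ in $L^1$. Since $\fh_Y(P)\leq d^C$, we have $\varphi_d\leq u^d+o(1)$. Thus every $L^1$-limit point of the functions $\varphi_d$ is at most $u_\lambda$.

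Fix $\ve>0$, and let $w_0$ be the constant function $-W(\lambda)-1$. The set
\[
\mathcal K:=\bigl\{\,u\ \omega\text{-psh}\;:\;u\leq u_\lambda,\ \ \sup u\geq w_0,\ \ \|u-u_\lambda\|_{L^1}\geq\ve\,\bigr\}
\]
is compact in $L^1$. By {\bf E4}, each $u\in\mathcal K$ lies strictly below a smooth $\omega$-psh function $w$ with $\eE(w)<-W(\lambda)$. By Hartogs' lemma, lying strictly below $w$ is an open condition on $\omega$-psh functions. So finitely many such functions $w_1,\dotsc,w_n$ suffice for all of $\mathcal K$.

We claim that for large $d$, every $P\in\mathcal G_d$ with $\|\varphi_d-u_\lambda\|_{L^1}\geq\ve$ satisfies $\varphi_d\leq w_j$ for some $j\in\{0,\dotsc,n\}$. Otherwise a sequence of counterexamples would have a subsequence converging to an element of $\mathcal K$, by the second paragraph, and this contradicts the choice of the $w_j$. By Lemma \ref{lemma: small}, each of the events $\{\varphi_d\leq w_j\}$ has probability $o(p_d)$. This proves the convergence of $\varphi_d$.

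The statement about currents follows from the Poincar\'e--Lelong formula $\frac1d[V_\bC]=\omega+dd^c\varphi_d$.
\end{proof}

\appendix

\section{Volumes of two kinds of tubes}

\begin{lemma}\label{lemma: r}
For every $t\geq0$ we have $\omega^m(\{r\leq t\})=\tanh^mt$.
\end{lemma}

\begin{proof}
Let $z=x+iy$, where $x$ and $y$ are independent standard Gaussian vectors in $\bR^{m+1}$. Then $[z]$ has law $\omega^m$. The eigenvalues $s_1\geq s_2$ of the Gram matrix of $x$ and $y$ have the Wishart density
\[
\mathrm{const}\cdot(s_1s_2)^{\frac{m-2}2}(s_1-s_2)\,e^{-\frac{s_1+s_2}2}.
\]
Moreover $|z|^2=s_1+s_2$ and $|z\cdot z|=s_1-s_2$. So $s:=1/\cosh r$ has density proportional to $s(1-s^2)^{\frac{m-2}2}$ on $[0,1]$. Hence $\tanh r=\sqrt{1-s^2}$ has density $mx^{m-1}$.
\end{proof}

\begin{lemma}\label{lemma: tube}
Let $\Delta\subset\bC^n$ be an algebraic hypersurface of degree at most $D$, let $\bB\subset\bR^n$ be a ball of radius $\rho$, and let $\delta\leq\rho$. The points of $\bB$ within distance $\delta$ of $\Delta$ fill a fraction at most $C_nD\delta/\rho$ of its volume.
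\end{lemma}

\begin{proof}
Take a maximal $4\delta$-separated family of such points. The complex balls of radius $2\delta$ about them are disjoint. Each contains a ball of radius $\delta$ centered on $\Delta$. By Lelong's inequality, each therefore meets $\Delta$ in a set of $(2n-2)$-dimensional volume at least $c\delta^{2n-2}$.

These balls lie in a slab of width $O(\rho)$ in the real directions and $O(\delta)$ in the imaginary directions. By Wirtinger's formula \cite[\S13]{Ch}, the volume of $\Delta$ in this slab is the sum of the volumes, counted with multiplicity, of its projections to the coordinate hyperplanes. So it is at most $CD(\rho\delta)^{n-1}$.

The family thus has at most $CD(\rho/\delta)^{n-1}$ members. The real balls of radius $4\delta$ about them cover the set in question.
\end{proof}

\end{document}
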